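\documentclass[12pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\rmi{\mathrm i}
\def\Re{\mathop{\mathrm{Re}}}
\def\Im{\mathop{\mathrm{Im}}}
\def\cA{\mathcal A}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\fz{\mathfrak z}
\allowdisplaybreaks

\begin{document}

\title{Three-point amplitudes of the loop model on a cylinder:\\
from the half-turn determinant\\ to the imaginary DOZZ formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dense loop model on a cylinder has a three-point amplitude, in which the loops encircling the upper end, the lower end and a marked point carry three independent weights. We show that for eigenvectors of the transfer matrix this amplitude is a determinant. For Bethe vectors it is a twisted form of Kuperberg's second factor for half-turn symmetric alternating-sign matrices. For the ground states, and for every bulk loop weight $0<n<2$, the leading asymptotics at large circumference is found, including the constant factor. It follows that the lattice structure constants converge to the imaginary DOZZ formula, as conjectured by Ikhlef, Jacobsen and Saleur.
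\end{abstract}

\section{Introduction}

A state of the dense loop model is a covering of the square lattice by non-crossing loops, each of weight $n$. For $n=1$ the model on a cylinder is closely tied to half-turn symmetric alternating-sign matrices. Their partition functions, computed by Kuperberg \cite{Kup} for even order and by Razumov and Stroganov \cite{RS} for odd order, give the normalization of its ground state \cite{DZZ}. Mitra and Nienhuis \cite{MN} found numerically that the connection extends to the number of loops surrounding a point.

For general $n$ this observable is a case of the three-point amplitude. Extending a proposal of Delfino and Viti \cite{DV}, Ikhlef, Jacobsen and Saleur \cite{IJS} conjectured that the normalized amplitude tends to the structure constant of Liouville theory with $c\le1$, the imaginary DOZZ formula \cite{Zam}. Further numerical evidence is given in \cite{JNRR,ACJ}. The continuum counterpart, for conformal loop ensembles, was proved by Ang, Cai, Sun and Wu \cite{ACSW}, and convergence of the lattice loops to these ensembles for $1\le n\le2$ is the subject of the recent preprint \cite{OAI}. The amplitude, however, counts loops of all sizes down to the lattice spacing, so a scaling limit does not determine its asymptotics. Moreover, for $n<1$ the corresponding random-cluster model lacks positive association.

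In the present paper we show that the half-turn determinant gives the amplitude for every $n$, and we use it to prove the conjecture on the lattice for $0<n<2$ and for all three special weights in $[0,2)$. No scaling limit of the loops is assumed.

In Section 2 we define the model and express the amplitude of two arbitrary eigenvectors as a determinant (Theorem \ref{t:1}). In Section 3 we describe the Bethe roots of the ground state and reduce the determinant to half its size (Theorem \ref{t:2}).

In Section 4 we prove that the outermost Bethe roots converge to the eigenvalues of a differential equation. In Section 5 the solutions of this equation are used to find the asymptotics of the amplitude (Theorem \ref{t:3}).

In Section 6 we deduce the imaginary DOZZ formula. We also obtain the exact asymptotics of a one-arm probability of the self-dual random-cluster model for all cluster weights in $(0,4)$.

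Several ideas are borrowed. Lemma \ref{l:1} was suggested by the factorizing basis of \cite{MS} and the quantum trace of \cite{BW}. Related determinants for scalar products in spin chains appear in \cite{KM,GLR}, and twisted Gaudin kernels appear in \cite{BG}. The continuation argument of Section 3 is modelled on \cite{DKKMT}, and equation (\ref{e:nlie}) is a form of the Destri--de~Vega equation \cite{DDV}. The link between Bethe roots and differential equations was discovered in \cite{DT,BLZ}. The use of shift relations for structure constants goes back to Teschner \cite{Tes}.

\section{Loop model on a cylinder}

\subsection{Definition of the model}

Throughout the paper
\[
0<\gamma<\pi/2,\qquad n=2\cos\gamma,\qquad \eta=\rmi\gamma,\qquad L=2m .
\]
The cylinder is paved with square tiles, $L$ in a row. On each tile the midpoints of the sides are joined by two disjoint arcs in one of the two possible ways. We mark a corner of one tile. A loop winding around the cylinder has weight $2\cos\varphi_1$ if it passes above the marked point, and $2\cos\varphi_2$ if it passes below. A contractible loop has weight $2\cos\theta$ if it surrounds the marked point, and $n$ otherwise. We write $\kappa=e^{\rmi\theta}$.

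Cut the cylinder along the horizontal circle through the marked point. Each half is a punctured disc with $L$ boundary points, and its state gives a \emph{link pattern}, that is, a non-crossing perfect matching up to isotopy in the punctured disc. The boundary segment between the points $k$ and $k+1$ is called gap $k$, with $k$ taken modulo $L$. The marked point lies in gap $0$. An arc isotopic to a gap is called \emph{small}. Every pattern has a small arc, and exactly one pattern $\alpha_k$ has its only small arc at gap $k$. Let $S_k(\Psi)$ be the coefficient of $\alpha_k$ in a linear combination $\Psi$ of patterns.

The Temperley--Lieb generator $e_k$ joins the strands at $k$ and $k+1$ and creates a small arc at gap $k$. A closed loop is replaced by its weight. Thus $S_ke_j=0$ for $j\ne k$. Gluing an upper pattern $\beta$ to a lower pattern $\alpha$ and multiplying the weights of the loops, we obtain a bilinear form $\langle\beta,\alpha\rangle_\theta$. The operators $e_1,\dots,e_{L-1}$ are symmetric for it.

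Attach a spectral parameter $\xi_j$ to the $j$th column and a parameter $\lambda$ to a row, and put $\Pi(\lambda)=\prod_j\sinh(\lambda-\xi_j)$. The tile joining its bottom side to its left side has weight $-\rmi\sinh(\eta/2+\lambda-\xi_j)$, and the other tile has weight $-\rmi\sinh(\eta/2-\lambda+\xi_j)$. Adding a row to the lower or to the upper half defines the two transfer matrices. Put
\[
\rho(x)=\frac{\sinh(\eta-x)}{\sinh x},\qquad R_k(x)=1+\frac{e_k}{\rho(x)} .
\]
If the strands at the positions $k,k+1$ have parameters $\xi,\xi'$, we \emph{exchange} them by applying $R_k(\xi-\xi')$ in the lower half and $R_k(\xi'-\xi)$ in the upper half. The Yang--Baxter equation and the identity $R_k(x)R_k(-x)=1$ have the usual consequences \cite{Bax}. A product of exchanges depends only on the resulting permutation, it intertwines the transfer matrices for the two orders of the columns, and transfer matrices with different $\lambda$ commute.

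Now let all $\xi_j=0$ and $0<\varphi\le\pi/2$, where $\varphi$ is the angle of the half considered. At $\lambda=0$ the transfer matrix is nonnegative. It is irreducible, since its terms include the rotation and the products of the rotation with each $e_k$, and these generate all annular diagrams. Its Perron vector $\Psi_\varphi$, normalized by $S_0(\Psi_\varphi)=1$, is the \emph{ground state}. It is invariant under rotation and reflection, so its eigenvalue $T(\lambda)$ is even and $T(\eta/2)=(-1)^m\Pi(\eta)$. The \emph{three-point amplitude} is
\[
Z(\varphi_1,\theta,\varphi_2)=\langle\Psi_{\varphi_1},\Psi_{\varphi_2}\rangle_\theta .
\]
It is symmetric in $\varphi_1,\varphi_2$. We abbreviate $Z(\varphi_i,\theta,\varphi_j)$ to $Z_{ij}(\theta)$.

\subsection{A lemma on link patterns}

Let the $\xi_j$ be generic. For $I\subset\{1,\dots,L\}$ let $X_I$ be the product of lower exchanges which brings the strands of $I$ to the first $|I|$ positions. Let $Y_I$ be the product of upper exchanges which brings them to the last $|I|$ positions. In both cases the order inside $I$ and inside its complement is preserved.

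\begin{lemma}\label{l:1}
For all patterns $\alpha$ and $\beta$ one has
\begin{equation}\label{e:form}
\langle\beta,\alpha\rangle_\theta=\sum_I\kappa^{|I|-m}\,S_{L-|I|}(Y_I\beta)\,S_{|I|}(X_I\alpha)\prod_{i\in I,\,j\notin I}\rho(\xi_j-\xi_i).
\end{equation}
\end{lemma}

\begin{proof}
Denote the right-hand side by $O(\beta,\alpha)$, and write $k=|I|$. Since $S_kR_j=S_k$ for $j\ne k$, the final order inside the two blocks is immaterial. Hence $O$ is unchanged if we exchange two neighbouring strands in both $\alpha$ and $\beta$ and transpose their parameters.

Each pair $i\in I$, $j\notin I$ is exchanged in exactly one of $X_I$, $Y_I$. We may therefore omit the last product in (\ref{e:form}) and use the factors $e+\rho(\xi_j-\xi_i)$ for the exchanges. Thus $O$ is rational in the variables $e^{2\xi_j}$, is bounded when one of them tends to $0$ or $\infty$, and can have poles only where two of them coincide. At $\xi_i=\xi_{i+1}$ the residues cancel in pairs. Indeed, if $I$ contains exactly one of $i,i+1$, the exchange of these strands can be made first, its residue is a scalar, and the set obtained by transposing $i$ and $i+1$ gives the opposite contribution. The invariance under exchanges removes the remaining poles. So $O$ does not depend on the $\xi_j$, and the invariance now says that $e_1,\dots,e_{L-1}$ are symmetric for $O$.

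We proceed by induction on $L$, using $\rho(x)+\rho(-x)=-n$. For $L=2$ we get
\[
O=2\cos\theta\,S_0\otimes S_0+2\cos\varphi_1\,S_0\otimes S_1+2\cos\varphi_2\,S_1\otimes S_0+n\,S_1\otimes S_1 ,
\]
as required. For larger $L$ we use the following observation. Suppose that the last exchanges before applying $S_k$ carry one end of a small arc through consecutive strands, the final exchange being at gap $k$. Then only the term $e$ of each factor contributes, because the first scalar term would leave a small arc at a wrong gap. The result is that the small arc is moved to gap $k$ with coefficient $1$, after which it can be deleted.

Let $\alpha$ and $\beta$ both have a small arc at gap $1$, and let $\alpha',\beta'$ be obtained by deleting it. If $I$ contains both or neither of $1,2$, this arc survives in one half and the term vanishes. Otherwise the exchange of $1$ and $2$ gives $n+\rho(\pm(\xi_1-\xi_2))$, and the observation applies in both halves. Adding the two cases, we find $O(\beta,\alpha)=n\,O(\beta',\alpha')$. So (\ref{e:form}) holds when both arguments lie in the image of $e_1$. By the symmetry of the $e_j$ and the relations $e_1^2=ne_1$, $e_j=e_j\cdots e_2e_1e_2\cdots e_j$, it holds when either argument lies in the image of some $e_j$ with $1\le j<L$.

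Only $\alpha=\beta=\alpha_0$ remains. If $I$ contains exactly one of $1,L$, the small arc at gap $0$ survives in one half and the term vanishes. If $I$ contains both or neither, the observation reduces the term to one for $L-2$ points, multiplied by $\kappa$ or $\kappa^{-1}$. Hence $O(\alpha_0,\alpha_0)=(2\cos\theta)^m=\langle\alpha_0,\alpha_0\rangle_\theta$.
\end{proof}

\subsection{Determinant representation}

By a polynomial of degree $d$ in $\lambda$ we mean a combination of $e^{-d\lambda},e^{(2-d)\lambda},\dots,e^{d\lambda}$.

\begin{theorem}\label{t:1}
Let the $\xi_j$ be generic, and let $\Psi_1$, $\Psi_2$ be common eigenvectors of the upper and of the lower transfer matrices, with eigenvalues $T_1(\lambda)$, $T_2(\lambda)$. Then
\begin{equation}\label{e:det1}
\langle\Psi_1,\Psi_2\rangle_\theta=S_0(\Psi_1)S_0(\Psi_2)\,\kappa^{-m}\,\frac{\det B(\kappa)}{\det B(0)},
\end{equation}
where $B(\kappa)$ sends a polynomial $p$ of degree $L-1$ to the values at $\xi=\xi_1,\dots,\xi_L$ of
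\begin{equation}\label{e:B}
p(\xi+\eta/2)+\kappa\,\frac{T_1(\xi+\eta/2)}{T_2(\xi-\eta/2)}\,p(\xi-\eta/2).
\end{equation}
\end{theorem}

\begin{proof}
Suppose that the strand $i$ stands first. At $\lambda=\xi_i-\eta/2$ the first tile is fixed. The lower transfer matrix then carries this strand to the last position by exchanges, rotates it back to the first position, and multiplies by $(-1)^m\Pi(\xi_i-\eta)$. In particular it is invertible. Applying this to the strands of $I$ in turn, we get
\[
S_{|I|}(X_I\Psi_2)=S_0(\Psi_2)\prod_{i\in I}\frac{(-1)^m\Pi(\xi_i-\eta)}{T_2(\xi_i-\eta/2)} .
\]
The same argument in the upper half, together with $S_L=S_0$, gives
\[
S_{L-|I|}(Y_I\Psi_1)=S_0(\Psi_1)\prod_{i\in I}\frac{T_1(\xi_i+\eta/2)}{(-1)^m\Pi(\xi_i+\eta)} .
\]
In $\prod_{i\in I}\Pi(\xi_i-\eta)/\Pi(\xi_i+\eta)$ the factors with both indices in $I$ give $(-1)^{|I|}$. So Lemma \ref{l:1} expresses the left-hand side of (\ref{e:det1}) as $S_0(\Psi_1)S_0(\Psi_2)$ times
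\begin{equation}\label{e:sum}
\sum_I\kappa^{|I|-m}\prod_{i\in I}\frac{T_1(\xi_i+\eta/2)}{T_2(\xi_i-\eta/2)}\prod_{i\in I,\,j\notin I}\frac{\sinh(\xi_i-\xi_j-\eta)}{\sinh(\xi_i-\xi_j)} .
\end{equation}
Expanding $\det B(\kappa)$ into Vandermonde determinants gives the same sum.
\end{proof}

For a Bethe vector the eigenvalue satisfies Baxter's equation
\begin{equation}\label{e:TQ}
T(\lambda)Q(\lambda)=e^{\rmi\varphi}\,\Pi(\lambda-\eta/2)\,Q(\lambda+\eta)+e^{-\rmi\varphi}\,\Pi(\lambda+\eta/2)\,Q(\lambda-\eta)
\end{equation}
with $Q(\lambda)=\prod_{j=1}^m\sinh(\lambda-u_j)$. Let $v_1,\dots,v_L$ be the roots of the two vectors taken together. By (\ref{e:TQ}) and Cauchy's determinant formula, (\ref{e:sum}) equals
\[
\kappa^{-m}\det\left[\frac1{\sinh(\eta/2-\xi_i+v_j)}+\frac{e^{\rmi(\theta-\varphi_1-\varphi_2)}}{\sinh(\eta/2+\xi_i-v_j)}\right]\bigg/\det\left[\frac1{\sinh(\eta/2-\xi_i+v_j)}\right].
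\]
At $\theta=\varphi_1+\varphi_2$ the numerator is Kuperberg's determinant for the factor denoted by $Z^{(2)}_{\mathrm{HT}}(2L)$ in \cite{RS}.

\section{The ground state}

From now on all $\xi_j=0$, so that $\Pi(\lambda)=\sinh^L\lambda$. We write $\hat F(k)=\int e^{\rmi k\lambda}F(\lambda)\,d\lambda$.

\subsection{Bethe roots}

The kernel
\[
G(\lambda)=\frac{\sin2\gamma}{\pi(\cosh2\lambda-\cos2\gamma)},\qquad \hat G(k)=\frac{\sinh((\pi/2-\gamma)k)}{\sinh(\pi k/2)},
\]
is positive and positive definite. For real $u_j$ let $N(\lambda)=\#\{j:u_j<\lambda\}$ and
\begin{equation}\label{e:z}
z(\lambda)=2\varphi+2L\int_{-\infty}^\lambda\frac{\sin\gamma\,dx}{\cosh2x-\cos\gamma}-2\pi\,(G*N)(\lambda).
\end{equation}
For real $\lambda$ the first term $P(\lambda)$ on the right of (\ref{e:TQ}) has argument $z/2$. Hence (\ref{e:TQ}) implies
\begin{equation}\label{e:TP}
TQ=2|P|\cos(z/2),\qquad T(u_j)Q'(u_j)=\rmi P(u_j)z'(u_j).
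\end{equation}
A tilde denotes the objects built from $-\varphi$ and $\tilde u_j=-u_{m+1-j}$.

\begin{lemma}\label{l:2}
For $0<\varphi\le\pi/2$ the ground state eigenvalue is positive on the real line. It satisfies (\ref{e:TQ}) with real $u_1<\dots<u_m$ depending continuously on $(\gamma,\varphi)$. One has $z'(u_j)>0$ and $|z-2\pi N|\le\pi$, and the same holds with tildes. Moreover,
\begin{equation}\label{e:T}
T(\lambda)\sin\varphi=|Q(\lambda+\eta)\tilde Q(\lambda+\eta)|\,\sin\frac{z(\lambda)-\tilde z(\lambda)}2,\qquad\lambda\in\mathbb R .
\end{equation}
\end{lemma}

\begin{proof}
The transfer matrix has the same spectrum as that of the six-vertex model with twist $\varphi$ and $m$ reversed arrows \cite{BKW,MDSA}, whose Bethe eigenvalues are given by (\ref{e:TQ}). Start at the free-fermion point $\gamma=\pi/2$, $\varphi=\pi/4$. There the equation $e^{\rmi z(u)}=-1$ has $m$ real solutions and $m$ solutions with $\Im u=\pi/2$. The $m$-element sets of solutions give a basis of eigenvectors, and $|T(0)|$ is proportional to $\prod|\coth u_j|$. So the real solutions give the simple dominant eigenvalue. They satisfy
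\begin{equation}\label{e:bethe}
z(u_j)=(2j-1)\pi,\qquad z'(u_j)>0,\qquad u_j<\tilde u_j .
\end{equation}
Move along a segment to the given $(\gamma,\varphi)$. While (\ref{e:bethe}) holds, the Jacobian matrix $z'(u_j)\delta_{jk}+2\pi G(u_j-u_k)$ is positive definite, and the solution continues analytically. The Perron eigenvalue is analytic too, so it continues to satisfy (\ref{e:TQ}).

Consider a first point at which (\ref{e:bethe}) might fail. The roots stay bounded: by (\ref{e:z}), $u_1\to-\infty$ would give $\pi\le2\varphi-(\pi-2\gamma)$, and $u_m\to\infty$ would give $(2m-1)\pi\ge2m\pi+2\varphi$. Limiting roots are distinct, because the values $z(u_j)$ are. Since $T$ is even, $\tilde Q$ satisfies (\ref{e:TQ}) with $-\varphi$. Eliminating $T$ and comparing degrees and leading coefficients, we find
\begin{equation}\label{e:wr}
e^{\rmi\varphi}Q(\lambda+\eta/2)\tilde Q(\lambda-\eta/2)-e^{-\rmi\varphi}Q(\lambda-\eta/2)\tilde Q(\lambda+\eta/2)=2\rmi\sin\varphi\;\Pi(\lambda).
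\end{equation}
Together with (\ref{e:TQ}) this gives (\ref{e:T}). It also shows that $Q$ and $\tilde Q$ have no common real zero, so $u_j<\tilde u_j$ persists.

The harmonic function $\arg(\tilde Q/Q)$ is therefore positive for $0<\Im\lambda<\pi/2$. It vanishes at infinity and on $\Im\lambda=\pi/2$. By (\ref{e:wr}) it is at most $\varphi$ on $\Im\lambda=\gamma/2$, hence also on $\Im\lambda=\gamma$. This means that $\varphi\le(z-\tilde z)/2<2\varphi\le\pi$. Thus $T>0$, and $z'(u_j)\ne0$ by (\ref{e:TP}). So (\ref{e:bethe}) never fails. Finally, by (\ref{e:TP}), $z$ is an odd multiple of $\pi$ only at the roots, which gives $|z-2\pi N|\le\pi$. The assertions with tildes follow by reflection.
\end{proof}

\subsection{A second determinant representation}

Put
\[
K_\theta(\lambda)=\frac1{2\pi\rmi}\left[\frac{e^{\rmi\theta}}{\sinh(\lambda-\eta)}-\frac{e^{-\rmi\theta}}{\sinh(\lambda+\eta)}\right],\qquad
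\hat K_\theta(k)=\frac{\cosh((\pi/2-\gamma)k+\rmi\theta)}{\cosh(\pi k/2)} .
\]
For a finite positive measure $\mu$ let $D(\theta;\mu)=\det(1+K_\theta)$, where $K_\theta(\lambda-\lambda')$ acts on $L^2(\mu)$. Subscripts $1,2$ now refer to the ground states with angles $\varphi_1,\varphi_2$.

\begin{theorem}\label{t:2}
Let $u_j$ be the zeros of $Q_1$. There is a number $c\ne0$, independent of $\theta$ and $\varphi_2$, such that
\[
Z_{12}(\theta)=c\,D(\theta;\mu_{12})\prod_{j=1}^m\frac{T_2(u_j)}{T_1(u_j)},\qquad
\mu_{12}=\sum_{j=1}^m\frac{2\pi\,T_1(u_j)}{z_1'(u_j)\,T_2(u_j)}\,\delta_{u_j}.
\]
\end{theorem}

\begin{proof}
The Perron vectors extend analytically to small $\xi_j$. So (\ref{e:det1}) holds for them, with $B(\kappa)p$ now the expression (\ref{e:B}) modulo $\xi^L$. By continuity we may assume that $\gamma,\varphi_2,\pi$ are rationally independent. For a polynomial $r$ of degree $m-1$ put
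\[
\mathcal Br=T_2(\lambda)r(\lambda)-\kappa^{-1}e^{\rmi\varphi_1}\Pi(\lambda-\eta/2)r(\lambda+\eta)-\kappa e^{-\rmi\varphi_1}\Pi(\lambda+\eta/2)r(\lambda-\eta).
\]
The map $\mathcal B$ is injective for every $\kappa\neq0$. Indeed, if $e^{k\lambda}$ and $e^{k'\lambda}$ are the highest and the lowest terms of $r$, then $\mathcal Br=0$ forces $(2m-k+k')\gamma\in\{0,\pm2\varphi_2\}+2\pi\mathbb Z$, which is impossible.

Write $r=Q_1\sum_kc_k/\sinh(\lambda-u_k)$, and let $\mu_j$ be the masses of $\mu_{12}$. By (\ref{e:TP}),
\[
(\mathcal Br)(u_j)=2\pi\rmi P_1(u_j)\sum_kA_{jk}c_k,\qquad A_{jk}=\delta_{jk}/\mu_j+K_\theta(u_j-u_k).
\]
If $Ac=0$, then $\mathcal Br=Q_1p$ with $p$ of degree $L-1$. Evaluate this equality at $\lambda=\xi\pm\eta/2$ modulo $\xi^L$, and use the consequences
\begin{gather*}
T_2(\xi+\eta/2)T_2(\xi-\eta/2)\equiv\Pi(\xi+\eta)\Pi(\xi-\eta),\\
T_1(\xi+\eta/2)Q_1(\xi+\eta/2)\equiv e^{-\rmi\varphi_1}\Pi(\xi+\eta)Q_1(\xi-\eta/2)
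\end{gather*}
of (\ref{e:TQ}). The values of $r$ drop out, and we get $B(\kappa)p=0$.

This injection of $\ker A$ into $\ker B$ works equally over the ring $\mathbb C[\kappa]/(\kappa-\kappa_0)^l$, for any $\kappa_0\ne0$ and any $l$. Hence $\det B$ vanishes at $\kappa_0$ to at least the order of $\det A$. The polynomial $\kappa^m\det A$ has degree $L$, and its extreme coefficients are nonzero Cauchy determinants depending only on $\gamma$ and the $u_j$. Since $\det B$ has degree at most $L$, the two polynomials are proportional. Comparing them at $\kappa=0$ proves the theorem.
\end{proof}

\section{A differential equation for the outermost roots}

We use the notation
\[
\nu_0=\frac\gamma\pi,\qquad\nu_i=\frac{\varphi_i}\pi,\qquad\sigma=\frac\theta\pi,\qquad b=1-\nu_0,\qquad a=\frac1{2\nu_0},
\]
\[
\omega=\int_0^1\sqrt{x^{2b}-x^2}\,\frac{dx}x=\frac{\sqrt\pi\,\Gamma(a-1/2)}{2\,\Gamma(a)},\qquad\Lambda=\nu_0\log\frac L\omega .
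\]
Note that $1/2<b<1$. In estimates, $C$, $c$, $\delta$ are positive constants independent of $L$.

\subsection{Solutions and their Wronskians}

Consider the equation
\begin{equation}\label{e:ode}
y''(t)=V(t)y(t),\qquad V=e^{2t}-Ee^{2bt}+w .
\end{equation}
We put $E=e^{2\lambda}$ and regard functions of $E$ also as functions of $\lambda$. The equation is invariant under $(t,\lambda)\to(t+\rmi\pi,\lambda+\eta)$.

We use the Liouville--Green approximation in Olver's form \cite[Ch.~6, Theorem 11.1]{Olv}. Let $V=V_0+V_1$, and let $\Re\int V_0^{1/2}dt$ be monotone along a path. Then there are solutions $V_0^{-1/4}\exp(\pm\int V_0^{1/2}dt)(1+\epsilon)$ with $|\epsilon|$ and $|\epsilon'/2V_0^{1/2}|$ at most $e^{\mathcal V}-1$. Here $\mathcal V$ is the integral of $|V_0^{-1/4}(V_0^{-1/4})''-V_1V_0^{-1/2}|$ along the path, from the end where the solution is small.

Let $\Theta(t)$ be the termwise primitive of $\sum_{0\le k\le a}\binom{1/2}k(-E)^ke^{(1-k/a)t}$. There is a unique solution $y$ with $y\sim e^{-t/2-\Theta}$ as $\Re t\to\infty$, $|\Im t|<3\pi/2$, and it is entire in $t$, $E$, $w$. Put $\chi=\omega E^a/a$ if $a$ is an integer, and $\chi=0$ otherwise. Then
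\[
y_\pm(t,\lambda)=e^{\pm\rmi\chi}\,y(t\pm\rmi\pi,\lambda\pm\eta)\sim\mp\rmi\,e^{-t/2+\Theta},
\]
and therefore
\begin{equation}\label{e:stokes}
y_++y_-=\cT_w\,y
\end{equation}
with $\cT_w$ entire in $E$ and $w$.

For $w=\nu^2$, $0<|\nu|\le1/2$, there is also a solution $\psi_\nu$, equal to $e^{\nu t}$ times a convergent power series in $e^{2t}$ and $Ee^{2bt}$ with constant term $1$. With $W[f,g]=fg'-f'g$, put
\[
\cQ_\nu=W[y,\psi_\nu],\qquad\cP_\nu=W[y_+,\psi_\nu]=e^{\rmi\chi-\rmi\pi\nu}\cQ_\nu(\lambda+\eta).
\]
At $E=0$ the solutions are Bessel functions, $\cQ_\nu>0$ and $\cT_w=2\cos\pi\sqrt w$. For real $\lambda$ let $\fz_\nu=2\arg\cP_\nu$, with $\fz_\nu(-\infty)=-2\pi\nu$, and let $\cN_\nu(\lambda)$ count the real zeros $\lambda_j<\lambda$ of $\cQ_\nu$. By (\ref{e:stokes}), relations (\ref{e:TP}) hold for $\cT_{\nu^2}$, $\cQ_\nu$, $\cP_\nu$, $\fz_\nu$.

\begin{lemma}\label{l:3}
The zeros of $\cQ_\nu$ in the $E$-plane are positive and simple. One has $\fz_\nu'(\lambda_j)>0$ and $|\fz_\nu-2\pi\cN_\nu|\le\pi$. For $E>0$ and $w\le1/4$ one has $\cT_w>0$.
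\end{lemma}

\begin{proof}
Let $\nu>0$ and $\varphi=\pi\nu$. In this proof $Q$ and $\tilde Q$ stand for $\cQ_{-\nu}$ and $\cQ_\nu$ divided by their values at $E=0$. From $2\nu y=\cQ_\nu\psi_{-\nu}-\cQ_{-\nu}\psi_\nu$ and
\begin{equation}\label{e:flux}
(\Im y'\bar y)'=\Im V\,|y|^2
\end{equation}
we get $\Im(\cQ_\nu\overline{\cQ_{-\nu}})=2\nu\Im E\int e^{2bt}|y|^2dt$. The two functions have no common zero, so their zeros are real and simple, and $\tilde Q/Q$ increases between its poles. For $E\le0$ the solution $y$ is positive and decreasing, so $\tilde Q\ne0$. Since $\tilde Q/Q=1$ at $E=0$, it has no pole for $E\le0$ either.

The Pl\"ucker relations for the Wronskians of $y,y_\pm,\psi_{\pm\nu}$ show that the left-hand side of (\ref{e:wr}) never vanishes and that (\ref{e:T}) holds with $T=\cT_{\nu^2}$. As in Lemma \ref{l:2}, the maximum principle gives $0<\arg(\tilde Q/Q)\le\varphi$ on $\Im\lambda=\gamma$. Hence $\cT_{\nu^2}>0$. At a zero of $Q$ the same relations and (\ref{e:TP}) give $2\sin\varphi\;\fz_{-\nu}'=-\cT_{\nu^2}Q'\tilde Q>0$. At a zero of $\tilde Q$ they give $2\sin\varphi\;\fz_\nu'=\cT_{\nu^2}\tilde Q'Q>0$. The bound on $\fz-2\pi\cN$ follows from (\ref{e:TP}).

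Now let $w\le0$, $E>0$, and fix $h$ with $\pi/2<h<\pi/2b$. On the line $\Im t=h$ we have $\Im V<0$, and $y_-$ decays at $+\infty$. By (\ref{e:flux}), $\Im y_-'\bar y_-$ has a positive limit at $-\infty$. If $\cT_w=0$, then $\rmi y_-$ is real on the real axis, and at $-\infty$ it is asymptotic to a real solution of $y''=wy$. Every such solution has $\Im y'\bar y\le0$ on $\Im t=h$, a contradiction. So $\cT_w$ keeps the sign it has at $E=0$.
\end{proof}

\subsection{Behaviour at large $E$}

Let $0<|\nu|\le1/2$ and $w\le1/4$ be independent, and let $\sigma\ne0$ be imaginary. Define
\begin{equation}\label{e:f}
f=\frac1{\cQ_\nu}\int_{-\infty}^\infty e^{\sigma t}\psi_\nu(t)\,y(t)\,dt ,
\end{equation}
where $y$ has the parameter $w$, while $\psi_\nu$ and $\cQ_\nu$ have the parameter $\nu^2$. The integrand is $O(e^{-t})$ at $+\infty$. Near $-\infty$ its series is integrated term by term, which amounts to analytic continuation in $\sigma$. We need the classical integral \cite[6.576.5]{GR}
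\begin{equation}\label{e:J}
J(\sigma,\nu,\nu')=\int_0^\infty x^{\sigma-1}\mathrm I_\nu(x)\mathrm K_{\nu'}(x)\,dx=2^{\sigma-2}\,\Gamma(1-\sigma)\prod_\pm\frac{\Gamma\bigl(\frac{\sigma+\nu\pm\nu'}2\bigr)}{\Gamma\bigl(1+\frac{\nu\pm\nu'-\sigma}2\bigr)},
\end{equation}
continued in the same way. At $E=0$ we have $f=J(\sigma,\nu,\sqrt w)$.

Put $V_0=e^{2t}-Ee^{2bt}$ and $\cA=\lim_{s\to\infty}\bigl(\int_{-\infty}^sV_0^{1/2}dt-\Theta(s)\bigr)$ for $E\notin[0,\infty)$. By scaling, $\cA$ is a real multiple of $(-E)^a$, to which $(\omega/\pi)E^a\log(-E)$ is added when $a$ is an integer. In both cases, for real $\lambda$,
\begin{equation}\label{e:A}
\Im\cA(\lambda+\rmi0)=-\omega E^a,\qquad\chi+\Im\cA(\lambda+\eta)=\omega E^a .
\end{equation}

\begin{lemma}\label{l:4}
The functions $\cQ_\nu$ and $\cQ_\nu f$ are entire of finite order in $E$. As $E\to\infty$ in a closed sector not containing the positive axis,
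\begin{align*}
\cQ_\nu&=c_\nu(-E)^{-\nu/2b}e^{\cA}\,(1+O(|E|^{-\delta})),\qquad c_\nu>0,\\
f&=(-E)^{-\sigma/2b}\bigl(b^{\sigma/b-2}J(\sigma/b,\nu/b,\sqrt w/b)+O(|E|^{-\delta})\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Olver's bound applies for $t\ge a\log|E|+C$, and the power series are controlled for $t\le-\log|E|$. On the interval between these points $|V|$ is bounded by a power of $|E|$. So Gronwall's inequality gives the finite order.

Put $x=(-E)^{1/2}e^{bt}/b$ and $X=|E|^\varepsilon$ with small $\varepsilon>0$. For real $t$ and $E$ in the sector, $\Re V_0^{1/2}\ge c|V_0|^{1/2}\ge c'|x|$, and $V_0',V_0''=O(V_0)$. Hence for $|x|\ge X$ the Liouville--Green approximations hold with relative error $O(1/X)$. In particular $y\approx V_0^{-1/4}\exp(\cA-\int_{-\infty}^tV_0^{1/2})$.

For $|x|\le X$ the term $e^{2t}$ is $O(|E|^{-1})$, and without it (\ref{e:ode}) is Bessel's equation in $x$. Volterra iteration, started at $-\infty$ for $\psi_\nu$ and at $|x|=X$ for $y$, gives
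\[
\psi_\nu\approx\Gamma(1+\nu/b)\,(2b)^{\nu/b}(-E)^{-\nu/2b}\,\mathrm I_{\nu/b}(x),\qquad y\approx(2/\pi b)^{1/2}e^{\cA}\,\mathrm K_{\sqrt w/b}(x).
\]
For $1\le|x|\le X$ the errors in the Bessel factors and in their $x$-derivatives are $O(|E|^{-\delta}|x^{-1/2}e^{\pm x}|)$. This proves the formula for $\cQ_\nu$.

It remains to compare $\psi_\nu y/\cQ_\nu$ with $b^{-1}\mathrm I_{\nu/b}\mathrm K_{\sqrt w/b}$. For $|x|\ge X$ both are $O(1/|x|)$. For $1\le|x|\le X$ they differ by $O(|E|^{-\delta}/|x|)$. For $|x|\le1$ both are given by convergent series determined by the data at $|x|=1$, and the termwise integrals differ by $O(|E|^{-\delta})$. Integration gives the formula for $f$.
\end{proof}

Put $\ell_w=\log(\cT_w/\cT_0)$.

\begin{lemma}\label{l:5}
Let $E\ge E_0>0$, $w\le1/4$ and $R=E^a+|w|^{1/2}$. Then
\[
|\partial_w\ell_w|+|\partial_\lambda\partial_w\ell_w|\le C/R,\qquad|\partial_w^2\ell_w|\le C/R^3,
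\]
and $\partial_w\ell_w<0$ for large $R$.
\end{lemma}

\begin{proof}
For bounded $R$ use Lemma \ref{l:3} and compactness. For large $R$ take $h$ as above, and put $t_1=\log R-C_1$ with a large constant $C_1$. Consider the polygonal path through $\infty-\rmi h$, $t_1-\rmi h$, $t_1+\rmi h$, $\infty+\rmi h$. Along it $|V|$ is comparable to $|e^{2t}|$. On the upper ray $c\le\arg(-V)\le\pi-c$, and the lower ray is symmetric. On the vertical part $Ee^{2bt}-w$ dominates $e^{2t}$, so $|\arg(-V)|\le\pi-c$. Hence $\Im\int(-V)^{1/2}dt$ is monotone along the path. These properties persist when $\lambda$ and $w/R^2$ receive small complex increments.

Olver's bound with $V_1=0$ thus applies to $y_+$ and $y_-$ on the whole path, with relative error $O(1/R)$. Now $\cT_w$ is a constant multiple of $W[y_-,y_+]$, and the normalizations of $y_\pm$ do not depend on $w$. Therefore
\[
\partial_w\log\cT_w=\int\frac{y_+y_-}{W[y_-,y_+]}\,dt=\int\frac{\rmi\,dt}{2(-V)^{1/2}}+O(R^{-2})=O(R^{-1}).
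\]
Cauchy's estimates give the other two bounds. For real parameters, the argument principle shows that the path encloses a single zero $t_0$ of $V$. It is real, and $t_0=\log R+O(1)$. Contracting the path turns the last integral into $-\int_{t_0}^\infty V^{-1/2}dt\le-c/R$.
\end{proof}

\subsection{Convergence of the roots}

Summing over the zeros of $\cQ_\nu$, define
\[
\mu^{\nu,w}=\sum_j\frac{2\pi\,\cT_{\nu^2}(\lambda_j)}{\fz_\nu'(\lambda_j)\,\cT_w(\lambda_j)}\,\delta_{\lambda_j}.
\]
For $\nu>0$ we glue two such measures into a measure $\mu_\Lambda^{\nu,w}$. On $\lambda<0$ it is the image of $\mu^{-\nu,w}$ under $\lambda\mapsto\lambda-\Lambda$, and on $\lambda>0$ it is the image of $\mu^{\nu,w}$ under $\lambda\mapsto\Lambda-\lambda$. For signed measures put $\|\mu\|=\sup\{|\int F\,d\mu|:|F|,|F'|\le1\}$. Finally, let
\[
\Sigma(w)=\sum_\pm\int(\cN_{\pm\nu_2}-\cN_{\pm\nu_1})\,\partial_\lambda\ell_w\,d\lambda .
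\]

\begin{lemma}\label{l:6}
The differences $\cN_\nu-\cN_{\nu'}$ are bounded, $e^{2a\lambda_j}$ is comparable to $j$, and the following statements hold.
\begin{itemize}
\item[\rm(a)] For compactly supported $F$ of bounded variation,
\[
\Bigl|\int F\,d\mu^{\nu,w}-\int_0^\infty F\,d\lambda\Bigr|\le C\int e^{-\delta\max(\lambda,0)}(|F|\,d\lambda+|dF|).
\]
\item[\rm(b)] $\|\mu_{12}-\mu_\Lambda^{\nu_1,\nu_2^2}\|\to0$ as $L\to\infty$.
\item[\rm(c)] $\int\log(T_2/T_1)\,d(N_1-N_2)\to\Sigma(\nu_2^2)-\Sigma(\nu_1^2)$ as $L\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $(z,N)$ and $(\fz_\nu,\cN_\nu)$ both satisfy
\begin{equation}\label{e:nlie}
z-z_0=-G*(2\pi N-z_0),\qquad|z-2\pi N|\le\pi,
\end{equation}
with $z-z_0$ bounded. The respective source terms are
\[
z_0=2L\arctan e^{2a\lambda}+\varphi/b\qquad\text{and}\qquad z_0=2\omega e^{2a\lambda}-\pi\nu/b .
\]
On the lattice this follows from (\ref{e:z}) by Fourier transformation. For the differential equation consider, in the strip $0<\Im\lambda<\pi/2$, the harmonic function
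\[
H=2\Im\bigl(\log\cQ_\nu-\cA+(\nu/2b)\log(-E)\bigr).
\]
By (\ref{e:A}), its values at the heights $0$, $\gamma$, $\pi/2$ are $z_0-2\pi\cN_\nu$, $\fz_\nu-z_0$, $0$. By Lemma \ref{l:4} it is bounded away from the real axis, and by Lemma \ref{l:3} its boundary values are then bounded too. Hadamard's factorization bounds $H$ by a power of $1+|E|$. So the Phragm\'en--Lindel\"of principle in a thin strip shows that $H$ is bounded. It is therefore a Poisson integral, and the Poisson kernel at height $\gamma$ is $G$. This proves (\ref{e:nlie}) and the first sentence of the lemma.

Next we estimate an arbitrary solution of (\ref{e:nlie}) with $z-z_0$ bounded. We have $z-z_0=g*(z-2\pi N)$, where $\hat g=\hat G/(1+\hat G)$. The kernel $g$ and its derivatives decay exponentially, so $z-z_0$ and its derivatives are bounded uniformly in $L$. Put $d=\max(\Lambda-|\lambda|,0)$ for the first source and $d=\max(\lambda,0)$ for the second. Where $d$ is large, $z'\ge ce^{2ad}$ and $|z''|\le Cz'$. Let $s$ be a $2\pi$-periodic function or measure of mean zero. For $F$ supported in this region, integration by parts gives
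\begin{equation}\label{e:osc}
\Bigl|\int F(\lambda)\,s(z(\lambda))\,d\lambda\Bigr|\le C\int e^{-d}(|F|\,d\lambda+|dF|).
\end{equation}
Apply this to the sawtooth $s(z)=z-2\pi N$. We find that $z-z_0$ and its derivatives are $O(e^{-\delta d})$. So is the convolution of $2\pi N-z_0$ with any kernel that decays exponentially together with its derivative. Applying (\ref{e:osc}) to $s(z)=2\pi\sum_j\delta(z-(2j-1)\pi)-1$ and using Lemma \ref{l:5}, we obtain (a).

Now translate the lattice functions so that $-\Lambda$ becomes the origin. The first source tends to the second with $\nu=-\varphi/\pi$. By Helly's theorem, along a subsequence, $N$ converges almost everywhere and $z$ converges locally uniformly with its derivatives. The limit solves (\ref{e:nlie}). If $k$ is the value of the limiting $N$ at $-\infty$, then (\ref{e:nlie}) gives $2\varphi-2\pi k\hat G(0)\ge(2k-1)\pi$, so $k=0$.

Put $\Delta=N-\cN_\nu$ for this limit. It is bounded and vanishes near $-\infty$. It is integrable, since $z-\fz_\nu=O(e^{-\delta\lambda})$. The inequalities in (\ref{e:nlie}) imply $\Delta\cdot(z-\fz_\nu)\ge0$, whereas $z-\fz_\nu=-2\pi G*\Delta$. As $\hat G>0$, we get $\Delta=0$. Thus $u_j+\Lambda\to\lambda_j$ and $z'(u_j)\to\fz_\nu'(\lambda_j)$ for each $j$. The right end is treated in the same way using $\tilde z$, and gives $\nu=\varphi/\pi$.

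It remains to study $\ell=\log(T_2/T_1)$. Put $Y=Q_2\tilde Q_2/(Q_1\tilde Q_1)$. Off the real axis, $(\log Y)'$ is the convolution of $-\sinh^{-2}\lambda$ with $N_2+\tilde N_2-N_1-\tilde N_1$. The sources cancel in this combination, so $(\log Y)'=O(e^{-\delta d})$. Also $\log Y=O(e^{2(\lambda+\Lambda)})$ to the left of the roots. By the Poisson formula for $H$, the translated $\log Y$ converges to the same expression in the functions $\cQ$ normalized at $E=0$. Formula (\ref{e:T}) now shows that $\ell(\lambda-\Lambda)\to\ell_{\nu_2^2}-\ell_{\nu_1^2}$ in $C^1_{\mathrm{loc}}$, and that $\ell'=O(e^{-\delta d})$ for $|\lambda|\le\Lambda+C$. Here we use that $(z-\tilde z)/2$ is close to $\varphi/b<\pi$ for large $d$.

The analytic continuation of (\ref{e:T}) gives the same bound on $\ell'$ along the segment $[0,\eta/2]$. Since $T_1(\eta/2)=T_2(\eta/2)$, we conclude that $\ell=O(e^{-\delta d})$ as well. Statement (c) follows by integration by parts and dominated convergence. In (b), the atoms converge where $d$ is bounded, and by (\ref{e:osc}) the region where $d$ is large makes a uniformly small contribution.
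\end{proof}

\section{Asymptotics of the amplitude}

\subsection{Estimates of determinants}

\begin{lemma}\label{l:7}
Let $|\Re\theta|<\pi/2$, and let $\mu,\mu'$ be finite positive measures whose masses on unit intervals are at most $C_0$. Then, with $C$ depending only on $C_0$ and $\gamma$,
\begin{equation}\label{e:lip}
|\log D(\theta;\mu)-\log D(\theta;\mu')|\le Ce^{2|\Im\theta|}\,\|\mu-\mu'\| .
\end{equation}
For the Lebesgue measure $\mu_\Lambda$ on $[-\Lambda,\Lambda]$ one has
\begin{equation}\label{e:kac}
\Bigl|\log\frac{D(\theta;\mu_\Lambda)}{D(0;\mu_\Lambda)}+\frac{\sigma^2}{2b}\log L\Bigr|\le Ce^{2|\Im\theta|}.
\end{equation}
Moreover, if $\|\mu-\mu_\Lambda\|$ is bounded, then $L^{\sigma^2/2b}D(\theta;\mu)/D(0;\mu)$ is locally bounded, uniformly in $L$, in a complex neighbourhood of $(-\pi,\pi)$.
\end{lemma}

\begin{proof}
Since $\Re\hat K_\theta>0$, the operator $1+K_\theta$ on any $L^2(\mu)$ has an inverse of norm at most $1$, and $\log D$ is holomorphic in the strip. Let $A:L^2(\mathbb R)\to L^2(\mu)$ be convolution with $e^{-|\lambda|}/2$. Let $K^\circ$ be the Fourier multiplier $(1+k^2)^2\hat K_\theta$, and put $X_\mu=A^*A$. Then $K_\theta=AK^\circ A^*$ and $D=\det(1+K^\circ X_\mu)$. The trace norm of $X_\mu-X_{\mu'}$ is at most $C\|\mu-\mu'\|$, as one sees by pairing with bounded operators. The operator
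\[
(1+K^\circ X_\mu)^{-1}K^\circ=K^\circ-K^\circ A^*(1+K_\theta)^{-1}AK^\circ
\]
has norm at most $Ce^{2|\Im\theta|}$. Linear interpolation between $\mu$ and $\mu'$ gives (\ref{e:lip}).

Write the operator $H=1+\tau K_\theta$ on $L^2(\mathbb R)$ in blocks, according to $[-\Lambda,\Lambda]$ and its complement. Then
\[
\log D(\theta;\mu_\Lambda)-\frac\Lambda\pi\int\log(1+\hat K_\theta)\,dk=\int_0^1\mathop{\mathrm{tr}}\bigl[H_{11}^{-1}H_{12}(H^{-1})_{22}H_{21}H_{11}^{-1}\bigr]\frac{d\tau}\tau .
\]
The Hilbert--Schmidt norms of $H_{12}$ and $H_{21}$ are at most $C\tau e^{|\Im\theta|}$. The factorization
\[
1+\hat K_\theta(k)=\frac{2\cosh\frac{(\pi-\gamma)k+\rmi\theta}2\,\cosh\frac{\gamma k-\rmi\theta}2}{\cosh(\pi k/2)}
\]
shows that the integral on the left, which is even in $\theta$, has second derivative $-\pi/(\gamma(\pi-\gamma))$. This proves (\ref{e:kac}).

Near any point of $(-\pi,\pi)$ we still have $\Re(1+\hat K_\theta)\ge c>0$, so the argument for $\mu_\Lambda$ remains valid. The inequality $|\det(1+X)|\le e^{\|X\|_1}$ then bounds $D(\theta;\mu)/D(\theta;\mu_\Lambda)$.
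\end{proof}

\subsection{Recursive relation in the loop weight}

For $|\Re x|<(1+b)/2$ and $|\Re\sigma|<1$ define
\begin{align*}
\log U(x)&=\int_0^\infty\left[\frac{x^2}b\,e^{-t}-\frac{\sinh^2(xt/2)}{\sinh(t/2)\sinh(bt/2)}\right]\frac{dt}t,\\
\log M(\sigma)&=\int_0^\infty\left[\frac{\sinh^2(\sigma t/2)}{2\cosh(\nu_0t/2)\sinh(t/2)\sinh(bt/2)}-\frac{\sigma^2}{2b}\,e^{-t}\right]\frac{dt}t .
\end{align*}
In terms of the entire function $\Upsilon_\beta$ of Liouville theory \cite{Zam}, with $\beta=\sqrt b$,
\begin{equation}\label{e:ups}
U(x)=\beta^{x^2/b}\,\Upsilon_\beta\Bigl(\frac{\beta+\beta^{-1}}2+\frac x\beta\Bigr).
\end{equation}
The second integral is that of Lukyanov and Zamolodchikov \cite{LZ}. Put
\[
\cU(\nu,\sigma,\nu')=\prod_{\pm,\pm}U\Bigl(\frac{\sigma\pm\nu\pm\nu'}2\Bigr),
\]
which is symmetric in its three arguments. Malmst\'en's integral for $\log\Gamma$ gives the first of the following identities, and the second is immediate:
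\begin{equation}\label{e:shiftU}
\frac{U(x+\nu_0/2)}{U(x-\nu_0/2)}=b^{2x/b}\,\frac{\Gamma(1-x)\,\Gamma(1+x/b)}{\Gamma(1+x)\,\Gamma(1-x/b)},\qquad
\frac{M(\sigma+\nu_0)}{M(\sigma-\nu_0)}=\frac{U(\sigma-\nu_0/2)}{U(\sigma+\nu_0/2)} .
\end{equation}

\begin{lemma}\label{l:8}
Let $0<\nu\le1/2$, $w\le1/4$ and $\mu=\mu_\Lambda^{\nu,w}$. For all sufficiently small imaginary $\theta\ne0$,
\[
\lim_{L\to\infty}\Bigl(\frac L{2\omega}\Bigr)^{2\sigma\nu_0/b}\frac{D(\theta+\gamma;\mu)}{D(\theta-\gamma;\mu)}
=\frac{M(\sigma+\nu_0)\,\cU(\nu,\sigma+\nu_0,\sqrt w)}{M(\sigma-\nu_0)\,\cU(\nu,\sigma-\nu_0,\sqrt w)} .
\]
\end{lemma}

\begin{proof}
The kernels
\[
C^\pm_\theta(\lambda)=e^{\pm\lambda}K_{\theta\mp\gamma}(\lambda)=\frac{e^{\rmi\theta}\coth(\lambda-\eta)-e^{-\rmi\theta}\coth(\lambda+\eta)}{2\pi\rmi}\pm\frac{\sin\theta}\pi
\]
have the Fredholm determinants $D(\theta\mp\gamma;\mu)$, and they differ by a constant. Consequently, if $(1+C^+_\theta)F=c_-$ on $L^2(\mu)$ with a constant $c_-\ne0$, then
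\begin{equation}\label{e:rank1}
\frac{D(\theta+\gamma;\mu)}{D(\theta-\gamma;\mu)}=1-\frac{2\sin\theta}{\pi c_-}\int F\,d\mu .
\end{equation}

We first solve this equation for a single measure $\mu^{\nu,w}$, allowing $\nu$ to have either sign. At a zero $\lambda_j$ of $\cQ_\nu$ the solution $\psi_\nu$ is subdominant at $+\infty$, so $\psi_\nu y_\pm=O(e^{-\Re t})$ between the lines $\Im t=0$ and $\Im t=\mp\pi$. Multiply (\ref{e:stokes}) by $e^{\sigma t}\psi_\nu$, integrate, and move the two integrals on the left to the latter lines. This gives
\[
\cT_w(\lambda_j)\,(\cQ_\nu f)(\lambda_j)=2\pi\rmi\,\cP_\nu(\lambda_j)F(\lambda_j),\qquad
F(\lambda)=\frac{e^{-\rmi\theta}f(\lambda+\eta)-e^{\rmi\theta}f(\lambda-\eta)}{2\pi\rmi} .
\]
By (\ref{e:TP}), the residue of $f$ at $\lambda_j$ is $F(\lambda_j)\,\mu^{\nu,w}(\{\lambda_j\})$. By Lemma \ref{l:4}, $F$ is bounded on the real line. It follows that
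\[
f(\lambda)=f(-\infty)+\int\bigl(\coth(\lambda-\lambda')+1\bigr)F(\lambda')\,d\mu^{\nu,w}(\lambda').
\]
Indeed, the difference of the two sides is entire of finite order in $E$, vanishes at $E=0$, and is $O(\log|E|)$ outside any sector around the positive axis. Substituting this formula into the definition of $F$, we get $(1+C^+_\theta)F=-f(-\infty)\sin\theta/\pi$ on the whole real line. By Lemma \ref{l:4}, a constant multiple $F_{\sigma,\nu}$ of $F$ satisfies $F_{\sigma,\nu}(\lambda)=e^{-\sigma\lambda/b}+O(e^{-\delta\lambda})$ at $+\infty$, and
\[
(1+C_\theta^+)F_{\sigma,\nu}=r(\sigma,\nu),\qquad
r(\sigma,\nu)=\frac{b^{2-\sigma/b}\sin\pi\sigma}{\sin(\pi\sigma/2b)}\,\frac{J(\sigma,\nu,\sqrt w)}{J(\sigma/b,\nu/b,\sqrt w/b)}\ne0 .
\]

Now return to $\nu>0$ and to the glued measure. Put
\[
\tilde F(\lambda)=\begin{cases}e^{\sigma\Lambda/b}F_{\sigma,-\nu}(\Lambda+\lambda),&\lambda<0,\\ e^{-\sigma\Lambda/b}F_{-\sigma,\nu}(\Lambda-\lambda),&\lambda>0,\end{cases}
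\qquad c_\pm=e^{\mp\sigma\Lambda/b}\,r(\mp\sigma,\pm\nu).
\]
The kernel $C^+_\theta$ decays exponentially at $-\infty$, and $C^-_\theta(-\lambda)=C^+_{-\theta}(\lambda)$. In the middle of the interval both expressions for $\tilde F$ are exponentially close to $e^{-\sigma\lambda/b}$. So Lemma \ref{l:6}(a) gives, with some $\delta>0$ which is the same for all small $\theta$,
\[
(1+C^+_\theta)\tilde F=c_-+O(e^{-\delta\Lambda})\quad(\lambda<0),\qquad
(1+C^-_\theta)\tilde F=c_++O(e^{-\delta\Lambda})\quad(\lambda>0).
\]
Comparing these relations at $\lambda=0$, we find
\[
c_--c_+=\frac{2\sin\theta}\pi\int\tilde F\,d\mu+O(e^{-\delta\Lambda}).
\]
Hence the first relation holds for $\lambda>0$ too.

The Fourier transform of $e^{-\varepsilon\lambda}C_\theta^+(\lambda)$ is
\[
\frac{\sinh((\pi/2-\gamma)(k+\rmi\varepsilon)+\rmi\theta)}{\sinh(\pi(k+\rmi\varepsilon)/2)} .
\]
Its argument is $O(\varepsilon+|\theta|/\varepsilon)$ uniformly in $k$. Fix a small $\varepsilon<\delta/4$ and then take $\theta$ small. The real part is then positive, so $(1+C_\theta^+)^{-1}$ has norm $O(e^{2\varepsilon\Lambda})$ on $L^2(\mu)$. Thus $F$ may be replaced by $\tilde F$ in (\ref{e:rank1}), and the ratio of determinants is $c_+/c_-+o(1)$. Finally, (\ref{e:J}) gives
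\[
\frac{J(-\sigma,\nu,\nu')}{J(\sigma,-\nu,\nu')}=2^{-2\sigma}\,\frac{\Gamma(1+\sigma)}{\Gamma(1-\sigma)}\prod_{\pm,\pm}\frac{\Gamma\bigl(1-\frac{\sigma\pm\nu\pm\nu'}2\bigr)}{\Gamma\bigl(1+\frac{\sigma\pm\nu\pm\nu'}2\bigr)},
\]
and (\ref{e:shiftU}) brings $c_+/c_-$ to the stated form.
\end{proof}

\begin{lemma}\label{l:9}
For the same measures, and for $|\Re\theta|<\pi/2$ or $-\pi<\theta<\pi$,
\[
\lim_{L\to\infty}\Bigl(\frac L{2\omega}\Bigr)^{\sigma^2/2b}\frac{D(\theta;\mu)}{D(0;\mu)}=M(\sigma)\,\frac{\cU(\nu,\sigma,\sqrt w)}{\cU(\nu,0,\sqrt w)} .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:6}(a), $\|\mu-\mu_\Lambda\|$ is bounded. Consider, at finite $L$, the logarithm of the ratio of the two sides. It is even and holomorphic in the strip, and it is $O(e^{2|\Im\theta|})$ by Lemma \ref{l:7}. The strip has width $\pi>2\gamma$, and by Lemma \ref{l:8} every subsequential limit has period $2\gamma$. Since $\pi/\gamma>2$, the growth bound excludes all nonconstant Fourier modes. So the limit equals its value at $\theta=0$, which is zero. Vitali's theorem and the last assertion of Lemma \ref{l:7} extend the convergence to $(-\pi,\pi)$.
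\end{proof}

\subsection{The normalization}

Lemma \ref{l:9} leaves undetermined a factor depending on $\varphi_1$ and $\varphi_2$. To find it we use imaginary $\theta$ and negative $w$.

\begin{lemma}\label{l:10}
One has
\[
\lim_{L\to\infty}\frac{Z_{12}(\gamma)^2}{Z_{11}(\gamma)Z_{22}(\gamma)}=\frac{\cU(\nu_1,\nu_0,\nu_2)^2}{\cU(\nu_1,\nu_0,\nu_1)\,\cU(\nu_2,\nu_0,\nu_2)} .
\]
\end{lemma}

\begin{proof}
For $w\le1/4$ put
\[
\Phi_L(\theta,w)=\Sigma(w)+\log\frac{D(\theta;\mu_\Lambda^{\nu_1,w})}{D(\theta;\mu_\Lambda^{\nu_2,w})},\qquad
\Omega(\theta,w)=\log\frac{\cU(\nu_1,\sigma,\sqrt w)}{\cU(\nu_2,\sigma,\sqrt w)} .
\]
Apply Theorem \ref{t:2} to $Z_{12}/Z_{11}$ and to $Z_{21}/Z_{22}$, and use Lemma \ref{l:6} and (\ref{e:lip}). We get
\[
\log\frac{Z_{12}(\gamma)^2}{Z_{11}(\gamma)Z_{22}(\gamma)}=\Phi_L(\gamma,\nu_2^2)-\Phi_L(\gamma,\nu_1^2)+o(1).
\]
Let $c_L(w)=\Phi_L(0,w)-\Omega(0,w)$. By Lemma \ref{l:9}, for every $\theta$ in the strip,
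\begin{equation}\label{e:c}
c_L(w)=\Phi_L(\theta,w)-\Omega(\theta,w)+o(1).
\end{equation}
We must show that $c_L(\nu_2^2)-c_L(\nu_1^2)\to0$. We do so by proving that $c_L$ is asymptotically affine and has sublinear growth.

The integral for $\log U$ shows that its third derivative is bounded in the strip $|\Re x|\le1/2$ and tends to zero at infinity there. By Taylor's formula,
\begin{equation}\label{e:Om}
\lim_{s\to\infty}\bigl(\Omega(\rmi s,w)-\Omega(\rmi s,0)\bigr)=0,\qquad\Omega(0,w)=O(1+|w|^{1/2}).
\end{equation}

Take $\theta=\rmi s$ with $s>0$, so that $K_\theta$ is positive definite, and let $w$ range over a compact interval. For either glued measure, with atoms $x_j$ and masses $\mu_j$, let $H$ be the inverse of the matrix $\delta_{jk}+\sqrt{\mu_j\mu_k}\,K_\theta(x_j-x_k)$. Let dots denote the $w$-derivatives of $l_j=-\log\mu_j$, which are values of the derivatives of $\ell_w$. Since $0\le H\le1$,
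\[
\Bigl|\partial_w^2\Bigl(\log D+\sum_jl_j\Bigr)\Bigr|=\Bigl|\sum_jH_{jj}(\ddot l_j+\dot l_j^2)-\sum_{j,k}|H_{jk}|^2\dot l_j\dot l_k\Bigr|\le\sum_jH_{jj}(|\ddot l_j|+2\dot l_j^2).
\]
By Lemma \ref{l:5}, $|\ddot l_j|+2\dot l_j^2=O(k^{-2})$ for the $k$th atom from the nearer end.

For each fixed $k$, the corresponding entry $H_{jj}$ tends to zero as $s\to\infty$, uniformly in $L$ and $w$. Indeed, for a Gaussian function $F$ centred at $x_j$ with $F(x_j)=1$, the variational characterization of $H$ gives
\[
\mu_jH_{jj}\le\frac1{2\pi}\int\frac{|\hat F|^2}{\hat K_{\rmi s}}\,dk+\sum_{i\ne j}\mu_i|F(x_i)|^2 .
\]
The sum is small for a narrow Gaussian, and the integral is then $O(e^{-s})$.

The difference of the sums $\sum_j\ddot l_j$ for the two measures tends to $\Sigma''(w)$. Hence
\[
\lim_{s\to\infty}\ \limsup_{L\to\infty}\ \sup_w|\partial_w^2\Phi_L(\rmi s,w)|=0 .
\]
By (\ref{e:c}) and (\ref{e:Om}), every second divided difference of $c_L$ at three fixed points tends to zero.

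Now take $\theta=0$ and $w\le-2$. By Lemma \ref{l:5},
\[
\ell_w\ge-C,\qquad|\ell_w|+|\partial_\lambda\ell_w|\le C\min(|w|^{1/2},|w|e^{-2a\lambda}).
\]
Thus $\Sigma(w)=O(|w|^{1/2}\log|w|)$. The measures $\mu_\Lambda^{\nu_i,w}$ have uniformly bounded masses on unit intervals, and $\|\mu_\Lambda^{\nu_i,w}-\mu_\Lambda^{\nu_i,0}\|=O(\log|w|)$. By (\ref{e:lip}) and (\ref{e:Om}), $c_L(w)=O(|w|^{1/2}\log|w|)$ uniformly in $L$. Also $c_L(\nu_1^2)$ is bounded. The divided difference at $w,\nu_1^2,\nu_2^2$ therefore gives
\[
\limsup_{L\to\infty}|c_L(\nu_2^2)-c_L(\nu_1^2)|\le C|w|^{-1/2}\log|w| .
\]
It remains to let $w\to-\infty$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{t:3}
Let $0<\gamma<\pi/2$, $0<\varphi_1,\varphi_2\le\pi/2$ and $-\pi<\theta<\pi$. As $L\to\infty$ through even values,
\begin{multline*}
\Bigl(\frac L{2\omega}\Bigr)^{\textstyle\frac{\theta^2-\gamma^2}{2\pi(\pi-\gamma)}}\,
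\frac{Z(\varphi_1,\theta,\varphi_2)}{\sqrt{Z(\varphi_1,\gamma,\varphi_1)\,Z(\varphi_2,\gamma,\varphi_2)}}\\
\longrightarrow\ \frac{M(\sigma)}{M(\nu_0)}\,\frac{\cU(\nu_1,\sigma,\nu_2)}{\sqrt{\cU(\nu_1,\nu_0,\nu_1)\,\cU(\nu_2,\nu_0,\nu_2)}},
\end{multline*}
where $\sigma=\theta/\pi$, $\nu_0=\gamma/\pi$, $\nu_i=\varphi_i/\pi$ and $2\omega=\sqrt\pi\,\Gamma\bigl(\frac\pi{2\gamma}-\frac12\bigr)/\Gamma\bigl(\frac\pi{2\gamma}\bigr)$.
\end{theorem}

\begin{proof}
By Theorem \ref{t:2}, $Z_{12}(\theta)/Z_{12}(\gamma)=D(\theta;\mu_{12})/D(\gamma;\mu_{12})$. By Lemma \ref{l:6}(b), Lemma \ref{l:7} and Vitali's theorem, Lemma \ref{l:9} holds for $\mu_{12}$ with $\nu=\nu_1$ and $w=\nu_2^2$. This gives the asymptotics of the ratio. Since $Z_{ij}(\gamma)>0$, the remaining factor is the square root of the quantity in Lemma \ref{l:10}.
\end{proof}

\section{Consequences}

\subsection{Structure constants}

The lattice structure constant of \cite{IJS,JNRR} is the combination of amplitudes from which the normalizations of the two ends and of the marked point cancel:
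\[
C_L=\frac{Z(\varphi_1,\varphi_2,\varphi_3)}{Z(\varphi_2,\varphi_2,\gamma)}
\left[\frac{Z(\varphi_2,\gamma,\varphi_2)\,Z(\gamma,\gamma,\gamma)}{Z(\varphi_1,\gamma,\varphi_1)\,Z(\varphi_3,\gamma,\varphi_3)}\right]^{1/2}.
\]
Apply Theorem \ref{t:3} to the numerator and the denominator of the first fraction. For $0<\varphi_i=\pi\nu_i\le\pi/2$ we obtain
\[
\lim_{L\to\infty}C_L=\cU(\nu_1,\nu_2,\nu_3)\left[\frac{\cU(\nu_0,\nu_0,\nu_0)}{\prod_{i=1}^3\cU(\nu_i,\nu_0,\nu_i)}\right]^{1/2}.
\]
When (\ref{e:ups}) is substituted, the powers of $\beta$ cancel. The result is the imaginary DOZZ formula with central charge $1-6(\beta-\beta^{-1})^2$ and momenta $\nu_i/2\beta$. It is symmetric in the three weights, although the lattice quantity has no such symmetry.

When all three special weights vanish, the limit multiplied by $\sqrt2$ is the constant of Delfino and Viti \cite{DV}. The endpoint values $n=0,2$, and the amplitudes with open loop ends considered in \cite{JNRR}, are not covered by our proof.

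\subsection{The random-cluster model}

For $\varphi_1=\varphi_2=\theta=\gamma$ all loops have the same weight. They are the cluster boundaries of the self-dual random-cluster model with cluster weight $n^2$ on the infinite cylinder. The cluster of the marked point winds around the cylinder exactly when no contractible loop surrounds this point. The probability of this event is $Z(\gamma,\pi/2,\gamma)/Z(\gamma,\gamma,\gamma)$. For every cluster weight in $(0,4)$ it is therefore asymptotic to
\[
\frac{M(1/2)\,\cU(\nu_0,1/2,\nu_0)}{M(\nu_0)\,\cU(\nu_0,\nu_0,\nu_0)}\,
\Bigl(\frac L{2\omega}\Bigr)^{\textstyle-\frac{\pi^2-4\gamma^2}{8\pi(\pi-\gamma)}} .
\]

The case $n=1$ provides an independent check of the constants. Here $\gamma=\pi/3$ and $\omega=1$, and the multiplication formulas for the gamma function reduce (\ref{e:shiftU}) and Theorem \ref{t:3} to
\[
\frac{Z(\gamma,\theta+\gamma,\gamma)}{Z(\gamma,\theta-\gamma,\gamma)}\sim L^{-\sigma}\,\frac{\Gamma((1+\sigma)/2)}{\Gamma((1-\sigma)/2)} .
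\]
This agrees with the product of Barnes functions which Mitra \cite{Mit} extracted from numerical data.

\end{document}
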